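\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathcal Z}
\newcommand{\M}{\mathcal M}
\newcommand{\tup}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\bl}{\operatorname{BL}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}
\title[Endpoint Kakeya-Brascamp-Lieb inequalities]{Quiver semi-stability and endpoint Kakeya-Brascamp-Lieb inequalities over valued fields}
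\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field with a discrete valuation. We prove an endpoint Kakeya-Brascamp-Lieb inequality over $K$ whose only transversality hypothesis is the semi-stability of a representation of the subspace quiver. When $K$ is a local field, such as $\QQ_p$ or $\mathbb F_q((t))$, we allow tubes of arbitrary directions and weight each tuple of tubes by its Brascamp-Lieb constant. There is no $\varepsilon$-loss, and the constant does not depend on $K$. This is the non-archimedean counterpart of theorems of Guth, Zhang and Zorin-Kranich.

We deduce a joints theorem for varieties over an arbitrary field, valid for every semi-stable configuration of tangent spaces. We also obtain a Brascamp-Lieb inequality for polynomial maps over any field and over $\ZZ/p^N\ZZ$. Our main tool is a theorem which attaches a weighted flag to each of finitely many unit balls. The flags have prescribed total weights, and they carry little weight along every algebraic variety.
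\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Fix integers $d\ge 2$ and $1\le d_1,\ldots,d_m\le d-1$, and a tuple $\tup=(p_1,\ldots,p_m)$ of positive real numbers with $\sum_j p_jd_j=d$. Let $K$ be a local field and let $T_j\subset K^d$ be a subspace of codimension $d_j$. The Brascamp-Lieb (BL) constant $\bl(T_1,\ldots,T_m)$ is the least constant, possibly infinite, such that
\begin{equation}\label{BL}
\int_{K^d}\prod_{j=1}^m f_j(w+T_j)^{p_j}\,dw\le \bl(T_1,\ldots,T_m)\prod_{j=1}^m\Big(\int_{K^d/T_j}f_j\Big)^{p_j}
\end{equation}
for all integrable $f_j\ge0$. The maps $K^d\to K^d/T_j$ form a representation of the $m$-subspace quiver. We call $(T_1,\ldots,T_m)$ \emph{$\tup$-semi-stable} if
\begin{equation}\label{ss}
\dim U\le\sum_{j=1}^m p_j\dim\big(U/(U\cap T_j)\big)\quad\text{for every subspace }U.
\end{equation}
Over $\RR$, Bennett, Carbery, Christ and Tao \cite{BCCT} proved that \eqref{ss} characterizes the finiteness of the BL constant. Chindris and Derksen \cite{CD} placed this result in quiver invariant theory, and computed BL constants by moving a representation to a geometric one. Condition \eqref{ss} makes sense over every field. It is therefore natural to ask how much of Brascamp-Lieb theory depends on semi-stability alone.

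If $f_j$ is a sum of indicator functions of unit balls, then $f_j(w+T_j)$ is a sum of indicator functions of parallel tubes. \emph{Kakeya-Brascamp-Lieb inequalities} allow the tubes to have different directions. Over $\RR$ they were proved with an $\varepsilon$-loss in \cite{BCT,BBFL}. The loss was removed by Guth \cite{Guth} for tubes around lines (see also \cite{CV}), and by Zhang \cite{Zhang18} and Zorin-Kranich \cite{ZK} in general. These endpoint proofs use algebraic topology and real integral geometry.

Over an arbitrary field, the corresponding question is the \emph{joints problem}. For lines it was solved in \cite{GK,KSS,Qui}, and with multiplicities in \cite{Zhang20}. Tidor, Yu and Zhao \cite{TYZ} treated varieties whose tangent spaces form a direct sum decomposition. Chao and Yu \cite{CY} treated flats which are coordinate subspaces in some basis at each joint. Most semi-stable representations are not of this form.

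In this paper, we prove the endpoint inequality over every non-archimedean local field, and the joints theorem for every semi-stable configuration over every field. We know of no earlier endpoint estimate over $\QQ_p$, even for lines.

\subsection{Our results}
From now on $K$ has a discrete valuation $v$, with valuation ring $\OO$, uniformizer $\pi$ and residue field $F$. A \emph{cell} is a coset of $\OO^d$ in $K^d$. A \emph{lattice} is a finitely generated $\OO$-submodule which spans $K^d$. We put
\[
|\tup|=\sum_{j=1}^m p_j,\qquad C=d^{\,2d(|\tup|-1)}.
\]
Note that $1<|\tup|\le d$. All families below may have repeated members.

Let $\Z_1,\ldots,\Z_m$ be finite families, and suppose that each cell $x$ comes with a function $\beta_x:\prod_j\Z_j\to[1,\infty]$. Following the use of entropy in \cite{CY}, we define
\begin{equation}\label{mult}
\mult(x)=\sup_\theta\,\exp\Big(\sum_{j=1}^m p_jH(\theta_j)-\EE_\theta\log\beta_x\Big).
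\end{equation}
Here $\theta$ runs over the probability measures on $\{\beta_x<\infty\}$, the $\theta_j$ are its marginals, and $H$ is the Shannon entropy. If there is no such measure, then $\mult(x)=0$.

Suppose first that $K$ is a local field. We normalize Haar measures so that $\OO^d$ and its image in each quotient space have measure one. A \emph{tube} is a set $\tau=L+\OO^d$, where $L$ is a flat (an affine subspace). Its direction and codimension are those of $L$. For a tuple of tubes, $\bl(\tau_1,\ldots,\tau_m)$ denotes the BL constant of their directions.

\begin{theorem}\label{thm-local}
Let $K$ be a non-archimedean local field, and let $\TT_j$ be a finite family of tubes of codimension $d_j$ for $1\le j\le m$.
\begin{enumerate}
\item (\textbf{Endpoint inequality}) Let $\beta_x=\bl(\tau_1,\ldots,\tau_m)$ if every $\tau_j$ contains $x$, and $\beta_x=\infty$ otherwise. Then
\[
\sum_x\mult(x)\le C\prod_{j=1}^m|\TT_j|^{p_j}.
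\]
\item (\textbf{Bounded BL constants}) If $\bl(\tau_1,\ldots,\tau_m)\le B$ for all tuples in $\prod_j\TT_j$, then
\[
\int_{K^d}\prod_{j=1}^m\Big(\sum_{\tau\in\TT_j}\one_\tau\Big)^{p_j}\le CB\prod_{j=1}^m|\TT_j|^{p_j}.
\]
\item (\textbf{Arbitrary directions}) If $p_1=\cdots=p_m=p$, then
\[
\int_{K^d}\Big(\sum_{\tau_1,\ldots,\tau_m}\bl(\tau_1,\ldots,\tau_m)^{-1/p}\,\one_{\tau_1}\cdots\one_{\tau_m}\Big)^p\le C\prod_{j=1}^m|\TT_j|^p.
\]
\end{enumerate}
\end{theorem}

For parallel tubes, part (2) is \eqref{BL} up to the factor $C$. For $d$ families of tubes around lines, with unit direction vectors $u_j$ and $p=1/(d-1)$, the weight in part (3) is $|\det(u_1,\ldots,u_d)|$. This gives the endpoint multilinear Kakeya inequality over $K$, with constant at most $d^4$.

Our second result allows any residue field and curved objects. A \emph{variety} is a Zariski closed subset of $\overline K^{\,d}$ of pure dimension. Its degree is the sum of the degrees of its components. We write $\deg\Z=\sum_{Z\in\Z}\deg Z$ for a family $\Z$.

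\begin{definition}\label{def-cross}
Let $y$ be a coset of a lattice $\Lambda$, and let $Z$ be a variety of dimension $k$. We say that $Z$ \emph{crosses $y$ in the direction $T\subset\Lambda/\pi\Lambda$} if there are a point $a\in y$ and a formal power series $\varphi(z_1,\ldots,z_k)$, with coefficients in $\Lambda$ and no constant term, such that:
\begin{enumerate}[(a)]
\item every polynomial vanishing on $Z$ vanishes on $a+\varphi$;
\item modulo $\pi\Lambda$, the series $\varphi$ is an injective linear map with image $T$.
\end{enumerate}
\end{definition}

For example, a flat with direction $T$ crosses every coset of $\Lambda$ that it meets, in the direction $\overline T=((T\cap\Lambda)+\pi\Lambda)/\pi\Lambda$.

\begin{theorem}\label{thm-var}
\begin{enumerate}
\item (\textbf{Varieties over valued fields}) Let $K$ be any discretely valued field, and let $\Z_j$ be a finite family of varieties of codimension $d_j$. Let $\beta_x=1$ if $Z_1,\ldots,Z_m$ cross the cell $x$ in directions which are $\tup$-semi-stable over $F$, and $\beta_x=\infty$ otherwise. Then
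\begin{equation}\label{main-var}
\sum_x\mult(x)\le C\prod_{j=1}^m(\deg\Z_j)^{p_j}.
\end{equation}
\item (\textbf{Joints}) Let $F$ be any field, and let $\Z_j$ be a finite family of varieties of codimension $d_j$ defined over $F$. For $x\in F^d$, let $\beta_x=1$ if $x$ is a smooth point of each of $Z_1,\ldots,Z_m$ and the tangent spaces are $\tup$-semi-stable. Let $\beta_x=\infty$ otherwise. Then \eqref{main-var} holds, with the sum taken over $x\in F^d$. In particular, its right side bounds the number of points at which such a tuple meets.
\item (\textbf{Polynomial maps}) Let $A=\OO/\pi^N\OO$, where $\OO$ is complete and $N\ge1$. Let $B_j:A^d\to A^{d_j}$ be polynomial maps of degree at most $\delta$. Let $\Omega\subset A^d$ be the set where their differentials modulo $\pi$ are surjective and have $\tup$-semi-stable kernels. Then, for all finitely supported $f_j\ge0$,
\[
\sum_{x\in\Omega}\prod_{j=1}^m f_j(B_j(x))^{p_j}\le C\delta^d\prod_{j=1}^m\Big(\sum_{u\in A^{d_j}}f_j(u)\Big)^{p_j}.
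\]
\end{enumerate}
\end{theorem}

Up to the constant, part (2) with $p_j=1/(m-1)$ and complementary tangent spaces is the theorem of \cite{TYZ}. Example \ref{example} gives a case with no coordinate structure. In part (3), the ring $A$ can be any field or any ring $\ZZ/p^N\ZZ$. Linear discrete BL inequalities go back to \cite{CDKSY}. Nonlinear versions are studied in \cite{Duncan} for algebraic maps over $\RR$, and in \cite{Joh} in a discrete setting.

Both theorems follow from Theorem \ref{thm-flags}, which constructs a weighted flag at each cell. These flags take the place of the norms in \cite{Guth,Zhang18,ZK}. We share the space of polynomials among the cells by means of \emph{handicaps}, an idea from \cite{YZ,TYZ}. The share of each cell is a space of polynomials over $F$. The main new step, Proposition \ref{prop-box}, extracts a flag from such a space by using products of its elements. It works in every characteristic and needs no preferred coordinates. To obtain the BL weights, we let the shape of the lattice vary from cell to cell.

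\section{Weighted flags and translation-invariant spaces of polynomials}
In this section $F$ is an arbitrary field.

\begin{definition}
A \emph{weighted flag} $\omega$ on $F^d$ consists of subspaces $0=E_0\subsetneq\cdots\subsetneq E_r=F^d$ and real numbers $\mu_1\le\cdots\le\mu_r$. The \emph{weight} of a subspace $T$ is
\[
\omega(T)=\sum_{i=1}^r\mu_i\dim\big((T\cap E_i)/(T\cap E_{i-1})\big).
\]
\end{definition}

Semi-stability enters only through the next lemma, which is the usual passage from subrepresentations to filtrations (compare \cite{King}).

\begin{lemma}\label{lem-ss}
Let $(T_1,\ldots,T_m)$ be a random tuple of subspaces of $F^d$, taking finitely many values, with $\operatorname{codim}T_j=d_j$. Suppose that
\begin{equation}\label{avg-ss}
\dim U\le\EE\sum_jp_j\dim\big(U/(U\cap T_j)\big)\quad\text{for every subspace }U.
\end{equation}
Then $\EE\sum_jp_j\,\omega(T_j)\ge(|\tup|-1)\,\omega(F^d)$ for every weighted flag $\omega$.
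\end{lemma}

\begin{proof}
Summation by parts gives
\[
\omega(T)=\mu_r\dim T-\sum_{i<r}(\mu_{i+1}-\mu_i)\dim(T\cap E_i).
\]
We have $\sum_jp_j\dim T_j=(|\tup|-1)d$. By \eqref{avg-ss}, $\EE\sum_jp_j\dim(T_j\cap E_i)\le(|\tup|-1)\dim E_i$. The lemma follows since $\mu_{i+1}-\mu_i\ge0$.
\end{proof}

The \emph{Hasse derivatives} of a polynomial $g(w)$ are the coefficients of $g(w+z)$ as a polynomial in $z$. We call a space $R\subset F[w_1,\ldots,w_d]$ \emph{translation-invariant} if it is closed under Hasse derivatives. Then $R\otimes\overline F$ is stable under all translations of $\overline F^{\,d}$. We write $R^i$ for the span of all products of $i$ elements of $R$, with $R^0=F$. We write $R|_T$ for the space of restrictions of elements of $R$ to a subspace $T$, taken as formal polynomials.

The following result is in the spirit of the box theorem of Bollob\'as and Thomason \cite{BT}. Its flag is built like a Harder-Narasimhan filtration.

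\begin{prop}\label{prop-box}
Let $R\ne0$ be a finite-dimensional translation-invariant space of polynomials on $F^d$. Then there is a weighted flag $\omega$ on $F^d$ such that
\[
\omega(F^d)=\log\dim R,\qquad \omega(T)\le\log\dim(R^d|_T)\quad\text{for every subspace }T\subset F^d.
\]
\end{prop}

\begin{proof}
All subspaces of $F^d$ below are defined over $F$. We extend scalars to $\overline F$ when computing with them, which changes no dimension.

If $g\neq0$ is a polynomial, then $g(\cdot+u)-g$ has smaller degree than $g$. So if a nonzero space of polynomials is stable under translations by a subspace $U$, its nonzero elements of least degree are $U$-invariant. In particular $1\in R$, and $R^i\subset R^{i+1}$.

For subspaces $U\subset U'$, let $R(U',U)$ be the space of $U$-invariant elements of $R|_{U'}$. We first prove two inequalities.

\smallskip
\noindent\textbf{Claim 1.} $\dim R|_{U'}\le\dim R|_U\cdot\dim R(U',U)$.

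Choose a linear projection $\rho:R|_{U'}\to R(U',U)$. Send $g\in R|_{U'}$ to the function $u\mapsto\rho(g(\cdot+u))$ on $U$. The kernel of this linear map is stable under translations by $U$ and contains no nonzero invariant. Hence it is zero. Point evaluations span the dual of $R|_{U'}$. So each coordinate of $\rho(g(\cdot+u))$ is a linear combination of functions $u\mapsto g(b+u)$ with $b\in U'$. These belong to $R|_U$. Thus $R|_{U'}$ embeds in $R|_U\otimes R(U',U)$.

\smallskip
\noindent\textbf{Claim 2.} Let $S$ and $S'$ be finite-dimensional spaces of polynomials on $U'$, and suppose that the elements of $S'$ are $U$-invariant. Then $\dim(SS')\ge\dim S|_U\cdot\dim S'$.

Choose $g_1,\ldots,g_s\in S$ whose restrictions form a basis of $S|_U$. After choosing a complement to $U$, regard them as polynomials on $U$ with coefficients in the polynomial ring of $U'/U$. The matrix of coefficients has rank $s$ at the origin of $U'/U$. So the $g_i$ are linearly independent over that ring. Their products with a basis of $S'$ are therefore linearly independent.

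\smallskip
Put $h(U)=\log\dim R|_U$, which takes finitely many values, and $E_0=0$. Given $E_{i-1}\ne F^d$, choose $E_i$ among the subspaces $U\supsetneq E_{i-1}$ so as to minimize
\[
\frac{h(U)-h(E_{i-1})}{\dim U-\dim E_{i-1}},
\]
and let $\mu_i$ be the minimum. The process ends with $E_r=F^d$ for some $r\le d$. For $U=E_{i+1}$ the displayed ratio is a weighted average of $\mu_i$ and $\mu_{i+1}$, so $\mu_{i+1}\ge\mu_i$. We have defined a weighted flag, and $\omega(F^d)=h(F^d)-h(0)=\log\dim R$.

Now let $T$ be a subspace, and put $T_i=T\cap E_i$. An $E_{i-1}$-invariant polynomial on $E_{i-1}+T_i$ is determined by its restriction to $T_i$. That restriction is $T_{i-1}$-invariant. By Claim 1 and the choice of $\mu_i$,
\begin{align*}
\log\dim R(T_i,T_{i-1})&\ge\log\dim R(E_{i-1}+T_i,E_{i-1})\\
&\ge h(E_{i-1}+T_i)-h(E_{i-1})\ge\mu_i\dim(T_i/T_{i-1}).
\end{align*}
Claim 2, with $S=R^{i-1}|_{T_i}$ and $S'=R(T_i,T_{i-1})$, gives
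\[
\dim R^i|_{T_i}\ge\dim R^{i-1}|_{T_{i-1}}\cdot\dim R(T_i,T_{i-1}).
\]
Multiplying these inequalities yields $\log\dim R^r|_T\ge\omega(T)$. Since $R^r\subset R^d$, the proof is complete.
\end{proof}

\section{Weighted flags from peaked polynomials}
We return to the valued field $K$. For a polynomial $g$ over $K$, let $v(g)$ be the least valuation of its coefficients. We need two elementary lemmas. The first one separates cells.

\begin{lemma}\label{lem-peak}
Let $X$ be a finite set of cells and let $x\in X$. There is a polynomial $h_x$ over $K$ with the following properties:
\[
v\big(h_x(a+z)-1\big)\ge1\ \text{ for }a\in x,\qquad v\big(h_x(a+z)\big)\ge1\ \text{ for }a\in x'\in X\setminus\{x\}.
\]
\end{lemma}

\begin{proof}
It suffices to check the conditions at one point of each cell. Choose $a\in x$, and points $a_1,\ldots,a_s$ in the other cells. Order them so that the maximum norms $\|a_i-a\|>1$ are non-decreasing. Let $c$ be a coordinate at which $\|a_i-a\|$ is attained, and put
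\[
\ell_i(w)=\frac{w_c-a_{i,c}}{a_c-a_{i,c}}.
\]
Then $\ell_i(a+z)\equiv1$ and $\ell_i(a_i+z)\equiv0$ modulo $\pi$. For $l<i$ we have $\|a_l-a_i\|\le\|a-a_i\|$, so $v(\ell_i(a_l+z))\ge0$. Take $h_x=\prod_i\ell_i^{n_i}$, where the positive integers $n_1,n_2,\ldots$ are chosen in turn so that
\[
n_i+\sum_{l<i}n_l\,v(\ell_l(a_i+z))\ge1.\qedhere
\]
\end{proof}

The second lemma is a form of an estimate of Amice \cite{Amice}. We include the proof.

\begin{lemma}\label{lem-amice}
Suppose that $F$ has $q$ elements. Let $g$ have degree at most $D$ and satisfy $g(\OO^d)\subset\OO$. Then $v(g(a+\pi^nz))\ge-Dq^{-n}$ for all $a\in\OO^d$ and $n\ge0$.
\end{lemma}

\begin{proof}
Choose representatives $\rho_0=0,\rho_1,\ldots,\rho_{q-1}$ of $F$ in $\OO$. For an integer $i=\sum_si_sq^s$ written in base $q$, put $u_i=\sum_s\rho_{i_s}\pi^s$. Each class modulo $\pi^s$ contains at least $\lfloor i/q^s\rfloor$ of the points $u_0,\ldots,u_{i-1}$, and the class of $u_i$ contains exactly that many. So $P_i(w)=\prod_{l<i}(w-u_l)$ satisfies, for $a\in\OO$,
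\[
v(P_i(a))\ge v(P_i(u_i))=\sum_{s\ge1}\lfloor i/q^s\rfloor,\qquad v(P_i(a+\pi^nz))\ge\sum_{s=1}^n\lfloor i/q^s\rfloor.
\]
Hence $Q_i=P_i/P_i(u_i)$ maps $\OO$ to $\OO$, and $v(Q_i(a+\pi^nz))\ge-iq^{-n}$.

The products $Q_{i_1}(w_1)\cdots Q_{i_d}(w_d)$ with $\sum_ci_c\le D$ form a basis of the polynomials of degree at most $D$. Their values at the points $(u_{l_1},\ldots,u_{l_d})$ with $\sum_cl_c\le D$ form a unitriangular matrix over $\OO$. So $g$ is an $\OO$-linear combination of these products, and the lemma follows.
\end{proof}

We also use Chardin's bound \cite{Chardin}. If $Z$ is a variety of dimension $k$, then the polynomials of degree at most $D$, restricted to $Z$, form a space of dimension at most
\begin{equation}\label{hilbert}
\binom{D+k}{k}\deg Z\le(D+1)^k\deg Z.
\end{equation}

Let $X$ be a finite set of cells. Suppose that each $x\in X$ is given a lattice $\Lambda_x\subset\OO^d$ of finite index $M_x$. The $M_x$ cosets of $\Lambda_x$ in $x$ are called the \emph{sub-cells} of $x$.

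\begin{theorem}\label{thm-flags}
Let $W:X\to(0,1]$ satisfy $\sum_xW(x)\le1$. Assume one of the following:
\begin{enumerate}[(A)]
\item $\Lambda_x=\OO^d$ for all $x\in X$;
\item $F$ is finite and $\Lambda_x\subset\pi^n\OO^d$ for all $x\in X$, where $n$ is sufficiently large in terms of $X$.
\end{enumerate}
Then there are weighted flags $\omega_x$ on the spaces $\Lambda_x/\pi\Lambda_x$ with the following properties.
\begin{enumerate}[(i)]
\item For each $x\in X$, we have $M_x\exp\omega_x(\Lambda_x/\pi\Lambda_x)\ge d^{-2d}\,W(x)$.
\item If a variety $Z$ crosses distinct sub-cells $y_1\subset x_1,\ldots,y_s\subset x_s$ in directions $T_1,\ldots,T_s$, then
\[
\sum_{i=1}^s\exp\omega_{x_i}(T_i)\le\deg Z.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: Valuations and peaks.}
Fix a basis $e^x_1,\ldots,e^x_d$ of each $\Lambda_x$. For a polynomial $g$ and a point $a\in x$, put
\[
g_a(z)=g\Big(a+\sum_iz_ie^x_i\Big).
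\]
The number $v(g_a)$ depends only on the sub-cell $y$ containing $a$. Call it $v_y(g)$, and let $v_x(g)$ be the minimum of $v_y(g)$ over the sub-cells of $x$. Translation by $\OO^d$ permutes the sub-cells of each cell, so it preserves every $v_x$. Also $v_x(gg')\ge v_x(g)+v_x(g')$.

Let $D_0$ bound the degrees of the polynomials $h_x$ of Lemma \ref{lem-peak}. It depends only on $X$. We have $(h_x)_a\equiv1$ modulo $\pi$ for $a\in x$, and $v_{x'}(h_x)\ge1$ for $x'\ne x$.

For each sub-cell $y\subset x$ there is also a polynomial $h_y$ with $(h_y)_a\equiv1$ for $a\in y$, and $v_{y'}(h_y)\ge1$ for all other sub-cells $y'$ of all cells in $X$. To get it, apply Lemma \ref{lem-peak} to the sub-cells of $x$, in the coordinates given by $\Lambda_x$, and multiply by a high power of $h_x$. Let $D_1$ bound the degrees of the $h_y$.

Define $\partial_x^\gamma g$ by $g(w+\sum_iz_ie_i^x)=\sum_\gamma(\partial_x^\gamma g)(w)z^\gamma$. For $a\in x$, the polynomial $(\partial_x^\gamma g)_a$ is a Hasse derivative of $g_a$. Put $\eta=0$ in case (A), and $\eta=|F|^{-n}$ in case (B). We claim that
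\begin{equation}\label{deriv}
v_x(\partial_x^\gamma g)\ge v_x(g),\qquad v_{x'}(\partial_x^\gamma g)\ge v_{x'}(g)-\eta\deg g\quad(x'\in X).
\end{equation}
The first inequality is clear, and so is the second in case (A). In case (B), all values of $g$ on $x'$ have valuation at least $v_{x'}(g)$. Lemma \ref{lem-amice} gives $v(g(a+\pi^nz))\ge v_{x'}(g)-\eta\deg g$ for $a\in x'$. Since $\Lambda_x$ and $\Lambda_{x'}$ lie in $\pi^n\OO^d$, the same bound holds for
\[
g\Big(a+\sum_iw_ie_i^{x'}+\sum_iz_ie_i^x\Big)
\]
as a polynomial in $(w,z)$. Its coefficient of $z^\gamma$ is $(\partial_x^\gamma g)_a(w)$. This proves \eqref{deriv}.

Since $d!<d^d$, we may assume that $n$ is so large that
\begin{equation}\label{eta}
d!\,(1+\eta D_0)^d<d^d.
\end{equation}

\smallskip
\noindent\textbf{Step 2: The share of a cell.}
For an integer $D\geq0$ and a vector of handicaps $\alpha\in\ZZ^X$, put
\[
\M_x(D,\alpha)=\{g\mid\deg g\le D,\ v_{x'}(g)\ge\alpha_{x'}-\alpha_x\text{ for all }x'\in X\}.
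\]
This $\OO$-module is stable under translation by $\OO^d$. Hence the $F$-vector space
\[
R_x(D,\alpha)=\{g_a\bmod\pi\mid g\in\M_x(D,\alpha)\}
\]
does not depend on the choice of $a\in x$. We view it as a space of polynomials on $\Lambda_x/\pi\Lambda_x$. Let $\one_x\in\ZZ^X$ be the unit vector at $x$, and let $N=\binom{D+d}{d}$. These spaces have four properties.
\begin{enumerate}[(a)]
\item Increasing $\alpha_{x'}$, for $x'\ne x$, can only shrink $R_x(D,\alpha)$.
\item $R_x(D,\alpha)\subset R_x(D+D_0,\alpha-\one_x)$.
\item For fixed $D$, we have $R_x(D,\alpha)=0$ when $\max_{x'}\alpha_{x'}-\alpha_x$ is large enough.
\item $\sum_xM_x\dim R_x(D,\alpha)\ge N$.
\end{enumerate}
Property (a) is clear, and (b) follows by multiplying by $h_x$. Each condition $v_x\ge0$ defines a lattice in the space of polynomials of degree at most $D$. So the differences $v_x-v_{x'}$ are bounded on the nonzero elements of that space, which gives (c).

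For (d), consider the lattice $\M=\{g\mid\deg g\le D,\ v_x(g)\ge\alpha_x\text{ for all }x\}$, of rank $N$. Choose a point $a$ in each sub-cell $y\subset x$, and send $g\in\M$ to the family of all reductions $\pi^{-\alpha_x}g_a\bmod\pi$. This maps $\M$ to $\bigoplus_xR_x(D,\alpha)^{\oplus M_x}$ with kernel $\pi\M$, and (d) follows.

\smallskip
\noindent\textbf{Step 3: Choice of handicaps.}
We show that for every $D$ there is an $\alpha$ with
\begin{equation}\label{share}
M_x\dim R_x(D+D_0,\alpha)\ge W(x)N\quad\text{for all }x\in X.
\end{equation}
Start with $\alpha=0$. As long as \eqref{share} fails, choose an $x$ at which it fails and replace $\alpha$ by $\alpha+\one_x$.

Suppose that $x$ has been chosen at least once. Then
\[
M_x\dim R_x(D+D_0,\alpha-\one_x)<W(x)N.
\]
Indeed, this holds right after the last time $x$ was chosen, and it persists by (a). By (b), we get $M_x\dim R_x(D,\alpha)<W(x)N$.

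If the process never stopped, then $\max_x\alpha_x$ would tend to infinity. By (c), from some point on, every $x$ not yet chosen would have $R_x(D,\alpha)=0$. Summing over $X$ would then contradict (d). So the process stops, and \eqref{share} holds.

\smallskip
\noindent\textbf{Step 4: The flags.}
Fix a large $D$ and an $\alpha$ satisfying \eqref{share}. Let $S_x$ be the span of all Hasse derivatives, including order zero, of the elements of $R_x(D+D_0,\alpha)$. This is a nonzero translation-invariant space. Put
\[
t=\lceil\eta(D+D_0)\rceil,\qquad D'=D+(t+1)D_0,\qquad D''=dD'+D_1.
\]
If $g\in\M_x(D+D_0,\alpha)$, then $h_x^t\,\partial_x^\gamma g\in\M_x(D',\alpha)$ by \eqref{deriv}. Therefore
\begin{equation}\label{product}
S_x\subset R_x(D',\alpha),\qquad S_x^d\subset R_x(dD',d\alpha).
\end{equation}

Apply Proposition \ref{prop-box} to $S_x$, and subtract $\log(D''+1)$ from all the numbers $\mu_i$. We obtain a weighted flag $\omega_x$ such that
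\begin{equation}\label{omega}
\exp\omega_x(\Lambda_x/\pi\Lambda_x)=\frac{\dim S_x}{(D''+1)^d},\qquad
\exp\omega_x(T)\le\frac{\dim S_x^d|_T}{(D''+1)^{\dim T}}
\end{equation}
for every subspace $T$. By \eqref{share}, $M_x\dim S_x\ge W(x)D^d/d!$. As $D\to\infty$, we have $D''/D\to d(1+\eta D_0)$. In view of \eqref{eta}, property (i) holds once $D$ is large.

\smallskip
\noindent\textbf{Step 5: Counting on a variety.}
Let $Z$, $y_i\subset x_i$ and $T_i$ be as in (ii), and let $k=\dim Z$. Let $a_i+\varphi_i$ be the corresponding parametrizations from Definition \ref{def-cross}. Put $r_i=\dim S_{x_i}^d|_{T_i}$.

Use \eqref{product} at the point $a_i$, and multiply by $h_{y_i}$. This gives polynomials $g_{i,1},\ldots,g_{i,r_i}$ of degree at most $D''$ such that:
\begin{itemize}
\item $v_{y_i}(g_{i,l})\ge0$, and the reductions modulo $\pi$ of the series $g_{i,l}(a_i+\varphi_i)$, for $1\le l\le r_i$, are linearly independent over $F$;
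\item $v_{y_{i'}}(g_{i,l})\ge d(\alpha_{x_{i'}}-\alpha_{x_i})+1$ for all $i'\ne i$.
\end{itemize}

We claim that no nontrivial $K$-linear combination
\[
g=\sum_{i,l}c_{i,l}\,\pi^{d\alpha_{x_i}}g_{i,l}
\]
vanishes on all the series $a_i+\varphi_i$. We may assume that all $c_{i,l}$ lie in $\OO$, and that $c_{i_0,l_0}$ is a unit for some $(i_0,l_0)$. Divide $g$ by $\pi^{d\alpha_{x_{i_0}}}$, substitute $a_{i_0}+\varphi_{i_0}$, and reduce modulo $\pi$. By the second property, the terms with $i\ne i_0$ disappear. By the first, the remaining sum is nonzero. This proves the claim.

The substituted series have coefficients in $K$, so the claim also holds for combinations over $\overline K$. Hence the restrictions of the $g_{i,l}$ to $Z$ are linearly independent. By \eqref{hilbert}, $\sum_ir_i\le(D''+1)^k\deg Z$. Together with \eqref{omega}, this proves (ii).
\end{proof}

\section{Kakeya-Brascamp-Lieb inequalities from weighted flags}
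\subsection{Multiplicities}
We first record two lower bounds for \eqref{mult}.

\begin{lemma}\label{lem-mult}
\begin{enumerate}[(a)]
\item If $\beta_x\le B$ on a product of subfamilies of sizes $N_1,\ldots,N_m$, then $\mult(x)\ge B^{-1}\prod_jN_j^{p_j}$.
\item If $p_1=\cdots=p_m=p$, then $\mult(x)\ge\big(\sum\beta_x^{-1/p}\big)^p$, where the sum is over all tuples.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the lower bounds are nonzero. For (a), take the uniform measure on the product. For (b), take $\theta$ proportional to $\beta_x^{-1/p}$, and use $\sum_jH(\theta_j)\ge H(\theta)$.
\end{proof}

To bound $\sum_x\mult(x)$, it suffices to consider a finite nonempty set $X$ of cells with one measure $\theta^x$ chosen at each of them, and to bound
\[
S=\sum_{x\in X}s(x),\qquad s(x)=\exp\Big(\sum_jp_jH(\theta_j^x)-b_x\Big),\qquad b_x=\EE_{\theta^x}\log\beta_x.
\]
We fix such a choice for the rest of this section, and put $W(x)=s(x)/S$.

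\begin{lemma}\label{lem-holder}
Suppose that there are numbers $G(x,Z)\ge0$, for $x\in X$ and $Z$ in any of the families $\Z_j$, such that $\sum_xG(x,Z)\le\deg Z$ for each $Z$, and
\begin{equation}\label{local}
\EE_{\theta^x}\sum_jp_j\log G(x,Z_j)\ge(|\tup|-1)\log\big(d^{-2d}W(x)\big)-b_x
\end{equation}
for each $x$. Then $S\le C\prod_j(\deg\Z_j)^{p_j}$.
\end{lemma}

\begin{proof}
Put $\Gamma_j(x)=\sum_{Z\in\Z_j}G(x,Z)$. By Jensen's inequality,
\[
\log\Gamma_j(x)\ge H(\theta_j^x)+\EE_{\theta^x}\log G(x,Z_j).
\]
So \eqref{local} gives $\prod_j\Gamma_j(x)^{p_j}\ge C^{-1}s(x)W(x)^{|\tup|-1}=C^{-1}S\,W(x)^{|\tup|}$. Take $|\tup|$-th roots, sum over $x$, and apply H\"older's inequality:
\[
(S/C)^{1/|\tup|}\le\sum_x\prod_j\Gamma_j(x)^{p_j/|\tup|}\le\prod_j\Big(\sum_x\Gamma_j(x)\Big)^{p_j/|\tup|}\le\prod_j(\deg\Z_j)^{p_j/|\tup|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-var}(1)]
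Apply case (A) of Theorem \ref{thm-flags}. Let $G(x,Z)$ be the largest value of $\exp\omega_x(T)$ over the directions $T$ in which $Z$ crosses $x$, and let it be $0$ if there is none. Property (ii) gives $\sum_xG(x,Z)\le\deg Z$.

Every tuple in the support of $\theta^x$ crosses $x$ in $\tup$-semi-stable directions, and $b_x=0$. So Lemma \ref{lem-ss} and property (i) give \eqref{local}. Now apply Lemma \ref{lem-holder}.
\end{proof}

\subsection{Semi-stable lattices}
Let $K$ be a local field with $|F|=q$. For a tuple $\mathbf T=(T_1,\ldots,T_m)$ of subspaces of codimensions $d_j$ and a lattice $\Lambda$, put
\[
\Phi_{\mathbf T}(\Lambda)=\frac{|\Lambda|}{\prod_j|(\Lambda+T_j)/T_j|^{p_j}},
\]
where $|\cdot|$ denotes Haar measure. Since $\sum_jp_jd_j=d$, we have $\Phi_{\mathbf T}(\pi\Lambda)=\Phi_{\mathbf T}(\Lambda)$. Testing \eqref{BL} on the indicator functions of the images of $\Lambda$ gives
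\begin{equation}\label{phi}
\Phi_{\mathbf T}(\Lambda)\le\bl(\mathbf T).
\end{equation}

The next lemma plays the part that the Kempf-Ness theorem plays in \cite{CD}. The argument is that of Langton's semi-stable reduction \cite{Langton}.

\begin{lemma}\label{lem-lattice}
Let $\mathbf T$ be a random tuple which takes finitely many values, each with finite BL constant. Then there is a lattice $\Lambda$ such that the reductions $\overline T_j\subset\Lambda/\pi\Lambda$ satisfy \eqref{avg-ss}. The same then holds for every $\pi^n\Lambda$.
\end{lemma}

\begin{proof}
The function $\Psi(\Lambda)=\EE\log_q\Phi_{\mathbf T}(\Lambda)$ is bounded above, by \eqref{phi}. Let $U\subset\Lambda/\pi\Lambda$ be a subspace, and let $\Lambda_U\subset\Lambda$ be its preimage. We have $(\Lambda_U+T_j)/(\pi\Lambda+T_j)\cong U/(U\cap\overline T_j)$. Comparing $\Lambda_U$ with $\pi\Lambda$, we get
\[
\Psi(\Lambda_U)-\Psi(\Lambda)=\dim U-\EE\sum_jp_j\dim\big(U/(U\cap\overline T_j)\big).
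\]
The right side takes only finitely many values as $\Lambda$ and $U$ vary. If $\Psi(\Lambda)$ is close enough to $\sup\Psi$, the right side is therefore non-positive for all $U$. This is \eqref{avg-ss}. Multiplication by $\pi^n$ identifies the reductions for $\Lambda$ with those for $\pi^n\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-local}}
Choose a flat $L$ for each tube $L+\OO^d$, and let $\Z_j$ be the family of flats obtained from $\TT_j$. Then $\deg\Z_j=|\TT_j|$. A tube contains a cell exactly when its flat meets that cell.

For each $x\in X$, apply Lemma \ref{lem-lattice} to the directions of a tuple with distribution $\theta^x$, and call the resulting lattice $\Lambda_x$. After multiplying these lattices by a high power of $\pi$, case (B) of Theorem \ref{thm-flags} applies. Let $\omega_x$ be the flags that it provides.

Suppose that a flat $L$ with direction $T$ meets $x$. Then $L\cap x$ is a coset of $T\cap\OO^d$. So $L$ crosses exactly
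\[
\nu_x(T)=[T\cap\OO^d:T\cap\Lambda_x]=\frac{|(\Lambda_x+T)/T|}{|\Lambda_x|}
\]
sub-cells of $x$, all in the direction $\overline T$. Put $G(x,L)=\nu_x(T)\exp\omega_x(\overline T)$. If $L$ misses $x$, put $G(x,L)=0$. Property (ii) gives $\sum_xG(x,L)\le1$.

Since $M_x=|\Lambda_x|^{-1}$, inequality \eqref{phi} shows that every tuple $\mathbf T$ of directions satisfies
\[
\sum_jp_j\log\nu_x(T_j)=(|\tup|-1)\log M_x-\log\Phi_{\mathbf T}(\Lambda_x)\ge(|\tup|-1)\log M_x-\log\bl(\mathbf T).
\]
Average this over $\theta^x$, and add the inequality of Lemma \ref{lem-ss}. We obtain
\[
\EE_{\theta^x}\sum_jp_j\log G(x,L_j)\ge(|\tup|-1)\big(\log M_x+\omega_x(\Lambda_x/\pi\Lambda_x)\big)-b_x.
\]
By property (i), this implies \eqref{local}. Lemma \ref{lem-holder} now proves part (1).

The integrands in parts (2) and (3) are constant on cells, and each cell has measure one. So these parts follow from part (1) and Lemma \ref{lem-mult}. \qed

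\section{Structural results for joints and polynomial maps}
In this section we deduce the rest of Theorem \ref{thm-var} from its first part. The link is that a smooth variety looks flat after magnification.

\begin{lemma}\label{lem-zoom}
Let $Z$ be a variety of dimension $k$, and let $\psi\in\OO[[z_1,\ldots,z_k]]^d$. Suppose that every polynomial vanishing on $Z$ vanishes on $\psi$, and that the differential of $\psi$ at $0$ is injective modulo $\pi$, with image $T$. Then for every $N\ge1$, the variety $\pi^{-N}Z$ crosses the cell $\pi^{-N}\psi(0)+\OO^d$ in the direction $T$.
\end{lemma}

\begin{proof}
Take $a=\pi^{-N}\psi(0)$ and $\varphi(z)=\pi^{-N}\big(\psi(\pi^Nz)-\psi(0)\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-var}(2)]
Let $K=F((t))$, and extend scalars in all the varieties. This preserves dimensions and degrees. At a smooth point $x\in F^d$, a variety $Z$ has a formal parametrization with coefficients in $F$. By Lemma \ref{lem-zoom}, $t^{-1}Z$ crosses the cell $t^{-1}x+\OO^d$ in the direction of the tangent space of $Z$ at $x$. Distinct points give distinct cells. So part (1), applied to the varieties $t^{-1}Z$, gives \eqref{main-var}. The last assertion holds because $\mult(x)\ge1$ whenever $\beta_x$ takes the value $1$.
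\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-var}(3)]
By approximation and homogeneity, we may assume that the $f_j$ take integer values. Lift each $B_j$ to a polynomial map over $\OO$ of the same degree, and lift each $u\in A^{d_j}$ to $\tilde u\in\OO^{d_j}$. Let $Z_{j,u}$ be the union of the components of codimension $d_j$ of the fibre $\{B_j=\tilde u\}$. By B\'ezout's inequality, $\deg Z_{j,u}\le\delta^{d_j}$. Let $\Z_j$ consist of $f_j(u)$ copies of each nonempty $\pi^{-N}Z_{j,u}$.

Let $x\in\Omega$ and $u=B_j(x)$. By Hensel's lemma, $x$ lifts to a point $\tilde x\in\OO^d$ with $B_j(\tilde x)=\tilde u$. The fibre is smooth of codimension $d_j$ at $\tilde x$. The formal implicit function theorem over $\OO$ gives a parametrization $\psi$ of $Z_{j,u}$ as in Lemma \ref{lem-zoom}, with $\psi(0)=\tilde x$. Its direction is the kernel of the differential of $B_j$ at $x$ modulo $\pi$.

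The cell $\pi^{-N}\tilde x+\OO^d$ depends only on $x$, and it determines $x$. By Lemma \ref{lem-mult}(a), its multiplicity is at least $\prod_jf_j(B_j(x))^{p_j}$. Now apply part (1), noting that $\deg\Z_j\le\delta^{d_j}\sum_uf_j(u)$ and $\sum_jp_jd_j=d$.
\end{proof}

\begin{ex}\label{example}
Let $d=5$ and $m=4$, with $d_j=3$ and $p_j=5/12$. The $T_j$ are then planes in $F^5$, or lines in $\PP^4$. Condition \eqref{ss} reads $\sum_j\dim(U\cap T_j)\le\frac85\dim U$. For $\dim U=1,2,3,4$, the left side must be at most $1,3,4,6$, respectively. This holds when the four lines satisfy the following conditions:
\begin{itemize}
\item no two of them meet, and no three lie in a hyperplane;
\item no line meets all four;
\item no plane contains one of them and meets the other three.
\end{itemize}
Four general lines have these properties. Such $T_j$ are not coordinate subspaces in any basis, since four disjoint coordinate planes need dimension eight.

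By Theorem \ref{thm-var}(2), any $N$ affine planes in $F^5$ determine $O(N^{5/3})$ points at which four of them meet in this way. The implied constant does not depend on $F$. The exponent is sharp: over $\QQ$, fix four general directions and take all planes with these directions through the points of $\{1,\ldots,L\}^5$. This gives $L^5$ points and $O(L^3)$ planes.
\end{ex}

\begin{rmk}
\begin{enumerate}
\item The constant $C$ is not optimal. For joints of lines, the asymptotically sharp constant was found in \cite{YZ}. Our argument loses a factor by passing from $R$ to $R^d$ in Proposition \ref{prop-box}. We do not know the sharp constant for general semi-stable data.
\item The proof of Theorem \ref{thm-flags} relies on the ultrametric inequality. It gives nothing new for tubes in $\RR^d$, where the endpoint inequality is the one in \cite{Guth,Zhang18,ZK}. Parts (2) and (3) of Theorem \ref{thm-var} do apply to the fields $\RR$ and $\mathbb C$.
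\end{enumerate}
\end{rmk}

\end{document}
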